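\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\def\h{\mathbb{H}}
\def\r{\mathbb{R}}
\def\s{\mathbb{S}}
\def\A{\mathcal{A}}
\def\I{\mathcal{I}}
\def\G{\mathcal{G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\LARGE The double bubble theorem in hyperbolic space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.8cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We prove the double bubble conjecture in the hyperbolic space $\h^{n+1}$, for every $n\geq1$ and every pair of volumes: the standard double bubble is the only least-area way to enclose and separate two given volumes. The main step is to show that a stable rotationally invariant double bubble with connected exterior is either standard or bounded by two disjoint spheres. The test functions are obtained by cutting and pasting the Jacobi functions of several Killing fields. On such functions the index form reduces to a sum of signed areas of plane polygons.

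\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} double bubble, hyperbolic space, constant mean curvature, stability, Jacobi functions.

\vspace*{0.2cm}
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm} 53A10, 49Q20, 53C42.}
\end{quote}

\section{Introduction}

Let $M$ be a simply connected space form. A double bubble in $M$ is a pair of disjoint regions of finite volume, not necessarily connected. Its area is the total area of the hypersurfaces that separate the two regions from each other and from the exterior. It is called {\it standard} if these hypersurfaces are three totally umbilical caps meeting at $120^\circ$ along a common boundary sphere. The double bubble conjecture asserts that the standard double bubble is the only one of least area among those enclosing two given volumes.

In Euclidean space the conjecture was proved by Foisy, Alfaro, Brock, Hodges and Zimba \cite{FABHZ} in dimension $2$. In dimension $3$ it is due to Hass and Schlafly \cite{HS} for equal volumes and to Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR} in general. Reichardt \cite{R} extended it to all dimensions. The spherical case was settled by Masters \cite{Mas} in dimension $2$ and by Milman and Neeman \cite{MN2} in all dimensions.

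Much less has been known in hyperbolic space. In $\h^3$, Cotton and Freeman \cite{CF} treated equal volumes. Corneli, Hoffman, Holt, Lee, Leger, Moseley and Schoenfeld \cite{C+} treated the case where the smaller volume is at least $85\%$ of the larger. Both papers rely on estimates which show that the two regions are connected. Milman and Xu \cite{MX} proved that standard bubbles are stable in all space forms. To our knowledge, the conjecture has remained open in $\h^3$ for general volumes, and in higher dimensions.

In this paper we prove it in $\h^{n+1}$ for all $n\geq1$ and all volumes (Theorem \ref{thm:main}). No a priori bound on the number of components and no numerical computation is used.

Our starting point is the way Souam \cite[Theorems 3.5 and 4.1]{S} studies stable surfaces in slabs. He cuts the Jacobi function of a Killing field along its nodal set and multiplies the pieces by different constants, which produces a volume-preserving test function. Arguments of this kind go back to \cite{RV,RS}, and were applied to Euclidean double bubbles in \cite{HMRR,R}. We let the Killing field itself change from one piece to the next, the cuts being made where the {\it difference} of the two Jacobi functions vanishes. In Section \ref{sec:jacobi} we compute the index form of such a function on a rotationally invariant double bubble. It is a sum of signed areas, weighted by the fluxes of the sheets (Proposition \ref{prop:paste}).

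In Section \ref{sec:stable} this formula turns stability into a statement about the turning of plane curves. We deduce that a stable rotationally invariant double bubble with connected exterior is standard or is bounded by two disjoint spheres (Theorem \ref{thm:stable}). The proof is an induction over nested toroidal bands. This tree structure was found by Hutchings \cite{H}, and Reichardt \cite{R} also argues by induction over it. The test functions used at the end of the proof are the skew fields of Milman and Neeman \cite{MN2}.

Finally, in Section \ref{sec:min}, we reduce the conjecture to Theorem \ref{thm:stable}. The two devices used there are known, and we include their proofs in $\h^{n+1}$. They are the symmetry argument of White and Hutchings \cite{H}, and the relaxation of the volume constraints to inequalities, as in \cite{FABHZ}.

\section{Preliminaries}\label{sec:prelim}

We fix $n\geq1$ and use the model
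\[
\h^{n+1}=\{(y,\xi)\in\r^2\times\r^n:\ -y_0^2+y_1^2+|\xi|^2=-1,\ y_0>0\},
\]
with the Lorentz product $\langle\cdot,\cdot\rangle$. A double bubble is a pair $E=(E_1,E_2)$ of disjoint sets of finite perimeter and of finite positive volumes $|E_1|,|E_2|$. Sets differing by a null set are identified. The exterior $E_0$ is the complement of $E_1\cup E_2$, and the area is
\[
\A(E)=\tfrac12\sum_{i=0}^2\mathrm{Per}(E_i).
\]
We call $E$ a {\it minimizer} if it has least area among double bubbles with the same two volumes.

The following facts are due to Almgren \cite{Al}, Taylor \cite{T}, and Colombo, Edelen and Spolaor \cite{CES}. See \cite[Part IV]{Mag} for an exposition, \cite[Chapter 13]{Mo} and \cite{CF} for existence in $\h^{n+1}$, and \cite{MN1,MN2} for the regularity statements in Riemannian manifolds.

\begin{theorem}\label{thm:reg}
Minimizers exist for all positive volumes. If $E$ is a minimizer, the $E_i$ can be taken open, with $E_1$, $E_2$ bounded, so that $\Sigma=\bigcup_i\partial E_i$ has the following properties.

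\smallskip
(I) The union $\Sigma^*$ of the reduced boundaries is a smooth hypersurface, open and of full measure in $\Sigma$. There are constants $\pi_0=0,\pi_1,\pi_2$ such that the interface between $E_i$ and $E_j$ has mean curvature $\pi_i-\pi_j$ with respect to the normal pointing into $E_i$.

\smallskip
(II) At every point of $\Sigma$, blow-ups of $E$ exist and are nontrivial, locally area-minimizing conical partitions of $\r^{n+1}$. The only such cones in $\r^2$ are the line and the union $\mathbf Y$ of three rays at $120^\circ$.

\smallskip
(III) If a blow-up at $p$ is a hyperplane, then $p\in\Sigma^*$. If it is $\mathbf Y\times\r^{n-1}$, then near $p$ the set $\Sigma$ consists of three $C^{1,\alpha}$ hypersurfaces meeting at $120^\circ$ along their common boundary.
\end{theorem}

Here and below, mean curvature means the sum of the principal curvatures.

We say that a double bubble is {\it regular} if $\Sigma$ is a finite union of compact smooth hypersurfaces, the {\it sheets}, with the following properties. Each sheet separates two different $E_i$ and has mean curvature as in (I). The sheets meet only along their boundaries, in threes and at $120^\circ$. Denote by $C$ the union of these boundaries. On each sheet, $N$ is a unit normal, $\sigma(X,X)=\langle\nabla_XX,N\rangle$ is the second fundamental form, and $T$ is the unit conormal pointing into the sheet.

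A function $u$ on the sheets, which changes sign together with $N$, is {\it admissible} if it is Lipschitz on each sheet and if at every point of $C$ there is a vector $W$ normal to $C$ with $u=\langle W,N\rangle$ on all three sheets. When the three normals are chosen to add up to zero, the last condition means that the three values of $u$ add up to zero. The index form is
\begin{equation}\label{eq:index}
\I(u,u)=\int_\Sigma\big(|\nabla u|^2-(|\sigma|^2-n)u^2\big)-\int_C\ \sum_{\text{3 sheets}}\sigma(T,T)\,\langle W,N\rangle\langle W,T\rangle .
\end{equation}
We say that $u$ {\it preserves the volumes} if $\int_{\partial E_i}u=0$ for $i=1,2$, the normal being the outer one. A regular double bubble is {\it stable} if $\I(u,u)\geq0$ for all admissible $u$ that preserve the volumes. A regular minimizer is stable; see \cite[Section 3]{HMRR}, and \cite{MN2} for Riemannian ambient spaces.

Suppose $E$ is stable and $\I(u,u)=0$ for such a $u$. Then $\I(u,\varphi)=0$ for every $\varphi$ of mean zero supported in the interior of one sheet. Hence $\Delta u+(|\sigma|^2-n)u$ is locally constant, and $u$ is smooth in the interior of every sheet.

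For any two volumes there is a standard double bubble in $\h^{n+1}$, unique up to isometries \cite{CF}. It is invariant under the rotations about a geodesic, its axis, which meets each cap at its centre. We call these three points the {\it poles}.

\begin{lemma}\label{lem:standard}
Let $E$ be a standard double bubble.

(i) The two caps which bound $E_0$ have nonzero mean curvature.

(ii) If the reflection in a hyperplane $P$ preserves $E_1$ and $E_2$, then $E$ is determined by its trace on $P$.
\end{lemma}

\begin{proof}
(i) A cap of zero mean curvature lies in a hyperplane. The other two caps leave this hyperplane on opposite sides and do not meet it again. So the flat cap is the middle one, which separates $E_1$ from $E_2$.

(ii) The reflection preserves each cap, so the poles lie on $P$, and they can be read off from the trace. Take the upper half-space model with vertical axis. The meridians of the caps are geodesic rays for the Poincar\'e metric of a Euclidean half-plane bounded by the vertical line, and their ideal endpoints are the poles. There is only one point from which three given ideal points are seen at equal angles.
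\end{proof}

\section{Jacobi functions on rotationally invariant double bubbles}\label{sec:jacobi}

In this section and the next, $E$ is a regular double bubble which is {\it rotationally invariant}. This means that $E_1$ and $E_2$ are invariant under $O(n)$ acting on the variable $\xi$. Write $\xi=\rho\,\omega$ with $\rho\geq0$ and $\omega\in\s^{n-1}$. The orbit space is the half-plane
\[
\Pi=\{(y,\rho)\in\h^2:\rho\geq0\},
\]
and the axis is its boundary $\{\rho=0\}$.

The quotient of $\Sigma$ is a finite network $\G\subset\Pi$. Its {\it edges} are smooth arcs or closed curves. Each end of an edge is either a point of the axis, reached orthogonally, or a {\it vertex}, where $\rho>0$ and three edges meet at $120^\circ$. The components of $\Pi\setminus\G$ are the {\it faces}.

The projection $(y,\rho)\mapsto y$ is a homeomorphism of $\Pi$ onto the convex set $\{y_0\geq\sqrt{1+y_1^2}\}$, and a diffeomorphism off the axis. We draw $\G$ in the $y$-plane, and denote by $[a,b]$ the determinant of two vectors of this plane.

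Let $\gamma=(y,\rho)$ be an edge parametrized by hyperbolic arc length. Let $N=(\nu,w)$ be its unit normal, with $\det(\gamma,\gamma',N)=1$, and let $k$ be its geodesic curvature. Then
\begin{equation}\label{eq:frenet}
\gamma''=\gamma+kN,\qquad N'=-k\gamma'.
\end{equation}
The corresponding sheet has principal curvatures $k$ and $-w/\rho$, the latter with multiplicity $n-1$. Its constant mean curvature is therefore
\begin{equation}\label{eq:h}
h=k-(n-1)\,w/\rho .
\end{equation}
Expand the vector $(0,1)\in\r^2\times\r$ in the Lorentz frame $(\gamma,\gamma',N)$, and compute the cofactors of this frame. This gives
\begin{equation}\label{eq:frame}
\rho'^2+w^2=1+\rho^2,\qquad \rho y-w\nu=\rho'y',\qquad [y,y']=w,\qquad [y',\nu]=-\rho .
\end{equation}
We set
\[
F=\rho^{n-1}[y',y''],\qquad V=1-k^2+(n-1)\rho'^2/\rho^2 .
\]
Up to a constant factor, $F$ is the flux of Korevaar, Kusner, Meeks and Solomon \cite{KKMS}. It changes sign when the edge is reversed.

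\begin{lemma}\label{lem:ode}
(i) The flux $F$ is constant along each edge, and it vanishes if the edge reaches the axis. The fluxes of the three edges leaving a vertex add up to zero.

(ii) On each edge, $(\rho^{n-1}y'')'=\rho^{n-1}Vy'$.

(iii) If $F=0$, the sheet is totally umbilical, $k=-w/\rho$, and $(\rho^{n-1}\rho')'=\rho^{n-1}V\rho$.
\end{lemma}

\begin{proof}
By \eqref{eq:frenet}--\eqref{eq:frame},
\[
F=-\rho^{n-1}(w+k\rho)=-\rho^{n-1}(nw+h\rho).
\]
Since $w'=-k\rho'$, we get $F'=-n\rho^{n-1}\rho'\big((n-1)w/\rho-k+h\big)=0$. At a point of the axis, $\rho=w=0$. For the three edges leaving a vertex, both the normals and the mean curvatures add up to zero. This proves (i).

Differentiating \eqref{eq:h} gives $k'=-(n-1)\rho'(k\rho+w)/\rho^2$. Moreover $y''=y+k\nu$ and $y'''=(1-k^2)y'+k'\nu$. Hence
\[
y'''+(n-1)\frac{\rho'}{\rho}\,y''=(1-k^2)y'+(n-1)\frac{\rho'}{\rho^2}(\rho y-w\nu)=Vy',
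\]
which is (ii). If $F=0$, then $w=-k\rho$ and so $\rho''=(1-k^2)\rho$. This gives (iii).
\end{proof}

Let $f$ be a function on the edges which is $O(\rho)$ at the axis and defines an admissible function on $\Sigma$. Put
\begin{equation}\label{eq:Q}
Q(f)=\sum_{\text{edges}}\int\rho^{n-1}(f'^2+Vf^2)\,ds-\sum_{\text{vertices}}\rho^{n-1}\sum_{e}k_e\,f_e\,\langle W,\gamma_e'\rangle .
\end{equation}
The inner sum runs over the three edges, oriented away from the vertex, and $W$ is defined by $f_e=\langle W,N_e\rangle$. By \eqref{eq:frame} we have $V=(n-1)/\rho^2-|\sigma|^2+n$. Therefore \eqref{eq:index} gives
\begin{align}
\I(f\omega_1,f\omega_1)&=\frac{|\s^{n-1}|}{n}\,Q(f),\label{eq:mode1}\\
\I(f,f)&=|\s^{n-1}|\Big(Q(f)-(n-1)\sum_{\text{edges}}\int\rho^{n-3}f^2\,ds\Big).\label{eq:mode0}
\end{align}
The function $f\omega_1$ is odd in $\xi_1$, so it preserves the volumes.

For $Z\in\r^2$, consider the Killing field $K_Z=\big(\xi_1Z,\,-\langle Z,y\rangle e_1\big)$ of $\h^{n+1}$. Its normal component is
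\[
\omega_1\langle Z,\rho\nu-wy\rangle=\omega_1[Z,y'],
\]
where the equality is again a cofactor identity. Thus $[Z,y']$ is the profile of a Jacobi function. It vanishes exactly where the tangent of the edge, in the $y$-plane, is parallel to $Z$.

We now allow $Z$ to vary. A {\it pasted field} is a map $Z:\G\to\r^2$ which vanishes near the axis and is locally constant except at finitely many jumps, each jump being parallel to $y'$ at the point where it occurs. An edge may also have a jump at its very end, between the value of $Z$ on the edge and the value at the vertex. Having oriented the edges, we denote by $Z^-$ and $Z^+$ the values before and after a jump.

\begin{proposition}\label{prop:paste}
If $Z$ is a pasted field, then $f=[Z,y']$ is admissible and
\[
Q(f)=-\sum_{\text{jumps}}F\,[Z^-,Z^+],
\]
where $F$ is the flux of the edge carrying the jump. In particular, if $E$ is stable, then
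\begin{equation}\label{eq:key}
\sum_{\text{jumps}}F\,[Z^-,Z^+]\leq0 .
\end{equation}
\end{proposition}

\begin{proof}
Since the jumps are parallel to $y'$, the function $f$ is continuous on each edge. At a vertex $p$ we have $f_e=[Z(p),y_e']$. These three values add up to zero, so $f$ is admissible. The corresponding vector $W$ satisfies $\langle W,N\rangle=[Z(p),y']$ for every positive frame $(p,\gamma',N)$. Applying this to the frame $(p,-N_e,\gamma_e')$ gives
\begin{equation}\label{eq:WT}
\langle W,\gamma_e'\rangle=-[Z(p),\nu_e].
\end{equation}

On an interval where $Z$ is constant, Lemma \ref{lem:ode} (ii) yields
\[
\rho^{n-1}(f'^2+Vf^2)=\big(\rho^{n-1}f\,[Z,y'']\big)'.
\]
So $Q(f)$ is a sum of contributions from jumps and from vertices. A jump at the end of an edge is covered by regarding the vertex as an interval of length zero.

A jump $Z^+-Z^-=\lambda y'$ contributes
\[
-\rho^{n-1}f\,[Z^+-Z^-,y'']=-\lambda F\,[Z^-,y']=-F\,[Z^-,Z^+].
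\]
By \eqref{eq:frenet} and \eqref{eq:WT}, a vertex $p$ contributes
\[
-\rho^{n-1}\sum_ef_e\big([Z(p),y]+k_e[Z(p),\nu_e]+k_e\langle W,\gamma_e'\rangle\big)=-\rho^{n-1}[Z(p),y]\sum_ef_e=0 .
\]
The last assertion follows from \eqref{eq:mode1}.
\end{proof}

\section{Stable rotationally invariant double bubbles with connected exterior}\label{sec:stable}

We now assume that $E$ is stable and that $E_0$ corresponds to a single face of $\G$, the unbounded one. All angles and orientations in this section refer to the $y$-plane, and $t(\theta)=(\cos\theta,\sin\theta)$.

Call an edge {\it outer} if it bounds $E_0$, and {\it inner} otherwise. Each vertex carries two outer edges and one inner edge. So the outer edges form disjoint simple curves, the {\it outer curves}, which are closed or have both ends on the axis. Each of them bounds a disc in $\Pi$, together with a segment of the axis in the second case. Since the exterior is connected, these discs are disjoint and do not meet the exterior. The inner edges are disjoint curves contained in the discs. We orient each outer curve so that its disc is on the left.

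Along an oriented arc of $\G$, let $\theta$ be a determination of the angle of $y'$ which is continuous on the edges and jumps by less than $\pi$ in absolute value at the vertices. Its total increment is the {\it turning} of the arc. On each edge, $\theta'$ has the sign of $F$.

A {\it strand} is an oriented compact arc $S\subset\{\rho>0\}$, contained in an outer curve or in a single edge, such that every inner edge issuing from an interior vertex of $S$ ends at another interior vertex of $S$. We call these inner edges the {\it chords} of $S$. A whole closed curve, cut at a point that is not a vertex, is allowed as $S$.

Disjoint chords in a disc cannot have interlacing ends. So the subarcs of $S$ spanned by its chords are nested or disjoint. Removing their interiors leaves finitely many arcs without interior vertices, the {\it free arcs} of $S$. For the same reason, if an inner edge joins the two ends of a subarc of an outer curve lying in $\{\rho>0\}$, that subarc is a strand.

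\begin{lemma}\label{lem:strand}
(A) All the free arcs of a strand have the same flux $F$. The turning $\tau$ of the strand satisfies $|\tau|\leq\pi$ and $\operatorname{sign}\tau=\operatorname{sign}F$, with the convention $\operatorname{sign}0=0$.

(B) Let $S_2\subset\{\rho>0\}$ be a subarc, from $p$ to $q$, of an outer curve $\Gamma$, and suppose that an inner edge $S_1$ joins $p$ to $q$. Then the edge of $\Gamma$ arriving at $p$ and the edge of $\Gamma$ leaving $q$ have the same flux $F$. If $a$ and $b$ are the values of $\theta$ along $\Gamma$ just before $p$ and just after $q$, then
\[
|b-a|<\pi\qquad\text{and}\qquad F\,(b-a)>0 .
\]
\end{lemma}

\begin{proof}
We use induction on the number of interior vertices. We first derive (B) from (A) for $S_1$ and $S_2$. We then derive (A) for a strand from (B) for its chords, if it has any.

\smallskip
{\it Proof of (B).} Orient $S_1$ from $p$ to $q$, and let $F_i$ and $\tau_i$ be the flux and the turning of $S_i$. By Lemma \ref{lem:ode} (i), both edges in the statement have flux $F=F_1+F_2$.

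Let $a_2$ and $b_2$ be the values of $\theta$ just after $p$ and just before $q$. At a vertex the three outgoing vectors $y'$ add up to zero, and the inner edge lies to the left of $\Gamma$. Hence the initial and final directions of $S_1$ have angles $a_1$ and $b_1$ with
\begin{equation}\label{eq:angles}
a_2<a<a_1<a_2+\pi,\qquad b_1<b<b_2<b_1+\pi .
\end{equation}
The curve formed by $S_2$ and the reverse of $S_1$ is a positively oriented Jordan curve. The theorem of turning tangents gives
\[
(b_2-a_2)+(b_1+\pi-b_2)-\tau_1+(a_2+\pi-a_1)=2\pi,
\]
that is, $\tau_1=b_1-a_1$. As $\tau_2=b_2-a_2$, it follows from \eqref{eq:angles} that
\[
\tau_1<b-a<\tau_2 .
\]
By (A), $|b-a|<\pi$. If $F_1\geq0$, then $\tau_1\geq0$, so $b-a$, $\tau_2$, $F_2$ and $F$ are all positive. If $F_2\leq0$, they are likewise $b-a$, $\tau_1$, $F_1$ and $F$ that are all negative. In both cases (B) holds.

It remains to consider $F_1<0<F_2$. Suppose that $F(b-a)\leq0$. By \eqref{eq:angles}, the nonempty intervals $(b_1,a_1)$ and $(a_2,b_2)$ and the closed interval with ends $a$ and $b$ meet pairwise. So they have a common point $\phi$. Write
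\[
t(\phi)=\alpha\,t(a)+\beta\,t(b),\qquad\alpha,\beta\geq0 .
\]
On $S_i$ choose a point $p_i$ just after $p$ and a point $q_i$ just before $q$, with tangent angles $a_i'$ and $b_i'$. Since $\theta$ is strictly monotone near the ends of $S_i$, we can arrange that $\phi$ lies strictly between $a_i'$ and $b_i'$, and that $0<\operatorname{sign}(F_i)(b_i'-a_i')<\pi$. Then
\[
t(\phi)=\alpha_i\,t(a_i')+\beta_i\,t(b_i'),\qquad\alpha_i,\beta_i>0 .
\]
Put $X=-\alpha\,t(a)$, and define $Z$ as follows:
\begin{itemize}
\item $Z=X$ at $p$ and on the two arcs from $p$ to $p_i$;
\item $Z=X+\alpha_i\,t(a_i')$ on $S_i$ between $p_i$ and $q_i$, and on all the chords of $S_i$;
\item $Z=X+t(\phi)=\beta\,t(b)$ on the two arcs from $q_i$ to $q$, and at $q$;
\item $Z=0$ elsewhere.
\end{itemize}
This is a pasted field. The jump at the end of the edge arriving at $p$, and the jump at the start of the edge leaving $q$, contribute nothing to \eqref{eq:key} because one of their two values is $0$. The two jumps on $S_i$ contribute
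\[
F_i\big([X,t(\phi)]+\alpha_i\beta_i\sin(b_i'-a_i')\big).
\]
Since $[X,t(\phi)]=-\alpha\beta\sin(b-a)$, the total is
\[
-F\alpha\beta\sin(b-a)+\sum_{i=1}^2F_i\,\alpha_i\beta_i\sin(b_i'-a_i')>0 .
\]
This contradicts \eqref{eq:key}, and (B) is proved.

\smallskip
{\it Proof of (A).} By (B), consecutive free arcs have the same flux $F$. If $F=0$, then (B) shows that there are no chords, and so $\tau=0$.

Suppose $F>0$; the case $F<0$ is symmetric. Then $\theta$ is strictly increasing on each free arc. By (B), it increases by an amount in $(0,\pi)$ from the end of one free arc to the start of the next. In particular $\tau>0$.

Assume that $\tau>\pi$. Choose successive points, interior to the free arcs, with angles $\theta_0<\dots<\theta_m$. We can do this so that consecutive angles differ by less than $\pi$, $\theta_m-\theta_0>\pi$, and no $\theta_j$ equals $\theta_0+\pi$. Let $j$ be the first index with $\theta_j>\theta_0+\pi$. Call $x_1,x_2,x_3$ the points with angles $\theta_0,\theta_{j-1},\theta_j$, and $t_1,t_2,t_3$ their unit tangents. The numbers
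\[
\lambda_1=[t_2,t_3],\qquad\lambda_2=[t_3,t_1],\qquad\lambda_3=[t_1,t_2]
\]
are positive, and $\lambda_1t_1+\lambda_2t_2+\lambda_3t_3=0$. Set $Z=\lambda_1t_1$ between $x_1$ and $x_2$, and $Z=\lambda_1t_1+\lambda_2t_2$ between $x_2$ and $x_3$, in both cases including the chords. Set $Z=0$ elsewhere. This is a pasted field, and the sum in \eqref{eq:key} equals $F\lambda_1\lambda_2\lambda_3>0$. This contradiction shows that $\tau\leq\pi$.
\end{proof}

We can now classify the stable configurations.

\begin{theorem}\label{thm:stable}
Let $E$ be a regular, rotationally invariant double bubble in $\h^{n+1}$, $n\geq1$, whose exterior is connected. If $E$ is stable, then either $E$ is standard, or $\Sigma$ is the union of two disjoint geodesic spheres centred on the axis.
\end{theorem}

\begin{proof}
A closed outer curve, or a closed inner edge, would be a strand with turning $\pm2\pi$. Lemma \ref{lem:strand} (A) excludes this. So every outer curve $\Gamma$ starts on the axis, and its first edge has zero flux.

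Suppose that some inner edge has both ends on $\Gamma$, and let $p$ be the first vertex of $\Gamma$ from which such an edge issues. The inner edges at the earlier vertices end on the axis, so they have zero flux. By Lemma \ref{lem:ode} (i), the edge of $\Gamma$ arriving at $p$ has zero flux too. This contradicts Lemma \ref{lem:strand} (B).

Therefore every inner edge reaches the axis. It follows that every face meets the axis, that $F=0$ on all edges, and that all the sheets are totally umbilical.

Next we show that there are at most two bounded faces. Assign a real number $c_D$ to each face $D$, with the value $0$ on the exterior. On an edge whose normal points from $D$ to $D'$, put
\[
f=(c_D-c_{D'})\,\rho .
\]
This function is admissible. By Lemma \ref{lem:ode} (iii), $\rho^{n-1}(f'^2+Vf^2)=(\rho^{n-1}ff')'$, and $\rho^{n-1}ff'$ vanishes on the axis. At a vertex we have
\[
f_e'=\langle W,N_e\rangle\langle\nabla\rho,\gamma_e'\rangle/\rho,\qquad k_e=-\langle\nabla\rho,N_e\rangle/\rho .
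\]
So the vertex contributes to $Q(f)$ the quantity
\[
-\rho^{n-2}\sum_ef_e\big(\langle\nabla\rho,\gamma_e'\rangle\langle W,N_e\rangle-\langle\nabla\rho,N_e\rangle\langle W,\gamma_e'\rangle\big).
\]
The expression in parentheses is the determinant of $\nabla\rho$ and $W$, which does not depend on $e$. As $\sum_ef_e=0$, we obtain $Q(f)=0$. By \eqref{eq:mode0}, $\I(f,f)\leq0$.

If there were three or more bounded faces, we could choose the $c_D$, not all zero, so that $f$ preserves the two volumes. Stability would give $\I(f,f)=0$, and $f$ would be smooth in the interior of each sheet. But $\rho=|\xi|$ is not smooth at a point where a sheet crosses the axis. So $c_D=c_{D'}$ across every edge that reaches the axis. Moving along the axis from the exterior, we find that all the $c_D$ vanish, a contradiction.

There are thus exactly two bounded faces. If they lie in different discs, $\Sigma$ consists of two disjoint spheres. Otherwise there is one disc and one inner edge. If this edge has both ends on the axis, $\Sigma$ consists of two nested spheres. If it has one end at a vertex, $\Sigma$ consists of three umbilical caps meeting at $120^\circ$, and $E$ is standard.
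\end{proof}

\section{Area-minimizing double bubbles in $\h^{n+1}$}\label{sec:min}

Let $A(v_1,v_2)$ be the least area of a double bubble of volumes $v_1,v_2>0$. We need three preparatory facts.

\begin{lemma}\label{lem:cont}
The function $A$ is continuous, and it tends to infinity with $v_1+v_2$.
\end{lemma}

\begin{proof}
The second claim follows from the isoperimetric inequality for $E_1\cup E_2$. Comparison with two balls shows that $A$ is locally bounded. It is then enough to show that one volume of a minimizer $E$ can be changed by $\pm\varepsilon$ at a cost which tends to $0$ with $\varepsilon$, locally uniformly in $(v_1,v_2)$.

To increase $|E_1|$, add a distant ball of volume $\varepsilon$. To decrease it, cover $\h^{n+1}$ by balls $B$ of volume $2\varepsilon$, with overlap bounded independently of small $\varepsilon$. Suppose that $|E_1\cap B|\leq\varepsilon$ for all of them. Summing the relative isoperimetric inequalities in these balls gives
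\[
\mathrm{Per}(E_1)\geq c(n)\,\varepsilon^{-1/(n+1)}|E_1|,
\]
which is false for small $\varepsilon$. So some ball $B'$ of volume at most $2\varepsilon$ has $|E_1\cap B'|=\varepsilon$. Transferring $E_1\cap B'$ to the exterior increases the area by at most the area of $\partial B'$. The same applies to $E_2$.
\end{proof}

Let $E$ be a minimizer and $P$ a hyperplane that bisects both $E_1$ and $E_2$. Denote by $E^+$ and $E^-$ the double bubbles obtained by keeping the part of $E$ on one side of $P$ and reflecting it. They have the same volumes as $E$, and
\[
\A(E)=\tfrac12\big(\A(E^+)+\A(E^-)\big)+\mathcal H^n(\Sigma^*\cap P).
\]
Hence $E^+$ and $E^-$ are minimizers, and $\mathcal H^n(\Sigma^*\cap P)=0$. The last equality means that $E^+$ and $E^-$ have the same trace on $P$. We call a hyperplane a {\it mirror} of $E$ if the reflection in it preserves $E_1$ and $E_2$.

\begin{lemma}\label{lem:sym}
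A minimizer with $n$ mutually orthogonal mirrors is rotationally invariant about their intersection.
\end{lemma}

\begin{proof}
We may assume that the mirrors are the hyperplanes $\{\xi_i=0\}$ and that $n\geq2$. Then $E$ is invariant under $\xi\mapsto-\xi$. So every hyperplane containing the axis bisects both regions.

Let $K=\xi_i\partial_{\xi_j}-\xi_j\partial_{\xi_i}$, and let $p\in\Sigma^*$ with $K(p)\neq0$. The hyperplane $P$ through $p$ orthogonal to $K(p)$ contains the axis. If $\Sigma^*$ crossed $P$ at $p$ transversally but not orthogonally, the minimizer $E^+$ would have a blow-up made of two half-hyperplanes at an angle different from $\pi$. Such a cone is not minimizing.

So the continuous function $|\langle N,K\rangle|/|K|$ takes only the values $0$ and $1$ on $\Sigma^*\cap\{K\neq0\}$. If it were equal to $1$ on an open set, the polar angle of $(\xi_i,\xi_j)$ would be locally constant there. An open piece of $\Sigma^*$ would then lie in a bisecting hyperplane, which is impossible. Hence $\langle N,K\rangle=0$ on $\Sigma^*$. The characteristic functions of $E_1$ and $E_2$ therefore have zero distributional derivative along all these fields $K$, and the lemma follows.
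\end{proof}

\begin{lemma}\label{lem:regular}
A rotationally invariant minimizer is regular.
\end{lemma}

\begin{proof}
We use Theorem \ref{thm:reg}. At a point of $\Sigma$ off the axis, a blow-up is invariant under the translations tangent to the orbit. It is therefore the product of a planar minimizing cone with $\r^{n-1}$, that is, a hyperplane or $\mathbf Y\times\r^{n-1}$.

At a point of the axis, a blow-up is invariant under $O(n)$. If $n\geq2$, its interfaces are minimal cones over round $(n-1)$-spheres. So it is the hyperplane orthogonal to the axis. If $n=1$, no interface lies along the axis, since the same region would be on both sides. This excludes a symmetric $\mathbf Y$, and leaves the line orthogonal to the axis.

By (III) and compactness, the quotient of $\Sigma$ is a finite network as in Section \ref{sec:jacobi}. Its edges solve the ordinary differential equation \eqref{eq:h}, so they are smooth up to the vertices.
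\end{proof}

We now come to our main result.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and $v_1,v_2>0$. Among all double bubbles in $\h^{n+1}$ with volumes $v_1$ and $v_2$, the standard double bubble has least area. Up to isometries and null sets, it is the only one that does. Moreover, $A(v_1,v_2)$ is strictly increasing in each variable.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:cont}, the function $A$ attains its minimum $m$ on $[v_1,\infty)\times[v_2,\infty)$. Call a double bubble {\it optimal} if $|E_1|\geq v_1$, $|E_2|\geq v_2$ and $\A(E)=m$. Optimal double bubbles exist, and each is a minimizer for its own volumes.

We claim that an optimal $E$ with $j$ mutually orthogonal mirrors is standard, for $0\leq j\leq n$. We argue by descending induction on $j$.

Let $j=n$. By Lemmas \ref{lem:sym} and \ref{lem:regular}, $E$ is rotationally invariant and regular, hence stable. Its exterior is connected. Indeed, a bounded component of $E_0$ could be added to a region adjacent to it, which would lower the area and decrease neither volume. So Theorem \ref{thm:stable} applies.

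Suppose that $\Sigma$ is the union of two disjoint spheres, nested or not. Translate one of them along the axis until it touches the other. The result is again optimal and rotationally invariant, but it is not regular. This contradicts Lemma \ref{lem:regular}. Hence $E$ is standard.

Now let $j<n$. The vectors of $\r^2\times\r^n$ which are Lorentz-orthogonal to the normals of the $j$ mirrors form a space of dimension at least $3$. On a $2$-sphere centred at the origin of this space, consider the map
\[
z\longmapsto\Big(\int_{E_1}\operatorname{sign}\langle z,x\rangle\,dx,\ \int_{E_2}\operatorname{sign}\langle z,x\rangle\,dx\Big).
\]
It is continuous and odd, so it has a zero $z$ by the Borsuk--Ulam theorem. Then $P=\{x\in\h^{n+1}:\langle z,x\rangle=0\}$ is a hyperplane which is orthogonal to the $j$ mirrors and bisects both regions. The double bubbles $E^+$ and $E^-$ are optimal and have $j+1$ mutually orthogonal mirrors. So they are standard. They have the same trace on $P$, and Lemma \ref{lem:standard} (ii) gives $E^+=E^-$. Thus $E=E^+$ is standard, and the claim is proved.

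Taking $j=0$, we see that every optimal $E$ is standard. By Lemma \ref{lem:standard} (i), the cap between $E_i$ and $E_0$ has nonzero mean curvature, for $i=1,2$. If $|E_i|>v_i$, a small deformation of this cap would lower the area while keeping both constraints. So every optimal double bubble has volumes exactly $v_1$ and $v_2$.

It follows that $m=A(v_1,v_2)$, and that $A>m$ at all other points of $[v_1,\infty)\times[v_2,\infty)$. This is the strict monotonicity. It also follows that every minimizer with volumes $v_1,v_2$ is optimal, hence standard. The standard double bubble with these volumes is unique up to isometries \cite{CF}, which completes the proof.
\end{proof}

\begin{remark}
Minimality, as opposed to stability, was used to obtain rotational invariance, regularity and a connected exterior, and to discard two disjoint spheres. We do not know whether Theorem \ref{thm:stable} holds without the hypotheses of rotational invariance and connected exterior.
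\end{remark}

\end{document}
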